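\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=3pt,topsep=3pt}
\setlist[enumerate,1]{label=\textup{(\alph*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\load}[2]{\|#1\|_{#2}}
\newcommand{\step}[2]{\par\vspace{6pt}\noindent\textbf{Step #1:} \textit{#2.}\par\vspace{6pt}}

\begin{document}

\title{Partitioning the edges of regular graphs into large trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Graham and H\"aggkvist conjectured that the edges of every $2\ell$-regular graph can be partitioned into copies of any given tree with $\ell$ edges. We prove this up to a polylogarithmic factor in the degree: for every tree with $\ell$ edges, every $2k\ell$-regular graph with $k\ge C\log^{20}(2\ell)$ has such a partition. Nothing is assumed about the shape of the tree, or about the order, girth or connectivity of the graph. This improves a result of Bensmail, Harutyunyan, Le, Merker and Thomass\'e, in which $k$ is exponential in $\ell$. We obtain the same bound for $k\ell$-regular bipartite graphs, and for arbitrary oriented trees in $k\ell$-regular digraphs.
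\end{abstract}

\section{Introduction}\label{sec:intro}

By a classical theorem of Petersen, the edges of a regular graph of even degree can be split into $2$-factors. The cycles in these factors may be short, and a long line of work asks for partitions of a regular graph into parts that are as large as its degree allows. For partitions of the vertex set, Magnant and Martin \cite{MM} conjectured that $n/(d+1)$ paths suffice in every $d$-regular graph on $n$ vertices. Gruslys and Letzter \cite{GL} proved this for $d=\Omega(n)$, even with cycles in place of paths, and they asked what happens in sparser graphs and in digraphs. Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser \cite{CDGHMM} obtained the bound $2n/(d+1)$ for all $d$, and the conjecture has very recently been proved in full \cite{MMproof}.

Partitions of the edge set are more demanding, since no edge may be avoided. Kotzig \cite{Kotzig} asked in 1957 which $d$-regular graphs can be decomposed into paths of length $d$. Montgomery, M\"uyesser, Pokrovskiy and Sudakov \cite{MMPS} showed that almost all edges of a $d$-regular graph can be decomposed into paths of length roughly $d$, and in the same paper they proved an approximate form of the conjecture of Magnant and Martin. The recent proof of the linear arboricity conjecture for large degrees \cite{LAC} decomposes all the edges, but it does not prescribe the lengths of the paths.

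What if every edge must be used and the parts are prescribed exactly? A \emph{$T$-decomposition} of a graph is a partition of its edges into copies of $T$. Graham and H\"aggkvist (see \cite{Haggkvist}) conjectured that, for every tree $T$ with $\ell$ edges, every $2\ell$-regular graph and every $\ell$-regular bipartite graph has a $T$-decomposition. The case of the complete graph $K_{2\ell+1}$ is Ringel's conjecture, which was proved for large $\ell$ by Montgomery, Pokrovskiy and Sudakov \cite{MPS} and by Keevash and Staden \cite{KS}; the latter authors also treat dense quasirandom graphs. H\"aggkvist \cite{Haggkvist} verified the conjecture when the girth of the graph is at least the diameter of the tree. Further cases were settled by Jacobson, Truszczy\'nski and Tuza \cite{JTT} and, for paths, by Kouider and Lonc \cite{KL}. The conjecture is open even for paths.

Petersen's theorem shows that the conjecture would give a $T$-decomposition of every $2k\ell$-regular graph, for every $k\ge1$. It is therefore natural to ask how small $k$ can be taken. In their proof of the Bar\'at--Thomassen conjecture, Bensmail, Harutyunyan, Le, Merker and Thomass\'e \cite{BHLMT} showed that the statement holds once $k$ is large enough in terms of $T$. Their argument needs $k$ to be exponential in $\ell$, and we know of no better bound that applies to all trees and all regular graphs. We show that a polylogarithmic $k$ is enough. Thus the trees may be as large as the degree of the graph, up to a polylogarithmic factor.

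\begin{thm}\label{thm:graph}
There is an absolute constant $C$ such that, if $T$ is a tree with $\ell\ge1$ edges and $k\ge C\log^{20}(2\ell)$ is an integer, then every $2k\ell$-regular graph has a $T$-decomposition.
\end{thm}

The bipartite half of the conjecture holds with the same loss.

\begin{thm}\label{thm:bip}
There is an absolute constant $C$ such that, if $T$ is a tree with $\ell\ge1$ edges and $k\ge C\log^{20}(2\ell)$ is an integer, then every $k\ell$-regular bipartite graph has a $T$-decomposition.
\end{thm}

Both results follow from a theorem about digraphs, in which the orientation of the tree is prescribed as well. Our digraphs are finite and have no loops or parallel arcs, but they may contain pairs of opposite arcs. A digraph is \emph{$r$-regular} if all of its in-degrees and out-degrees equal $r$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $T$ be an oriented tree with $\ell\ge1$ edges, let $k\ge C\log^{20}(2\ell)$ be an integer, and let $D$ be a $k\ell$-regular digraph. Then the arcs of $D$ can be partitioned into copies of $T$ in such a way that each vertex of $D$ plays the role of each vertex of $T$ in exactly $k$ copies.
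\end{thm}

We do not reach $k=1$, so the conjecture of Graham and H\"aggkvist itself remains open. The next section explains the proof and reduces it to three lemmas.

\section{Overview}\label{sec:overview}

\subsection{Outline of the proof}

We start $k$ copies of $T$ at each vertex of $D$ and grow all of them together, one edge of $T$ at a time. Each edge of $T$ receives its own $k$-regular spanning subdigraph of $D$. When that edge is embedded, there are $k$ copies and $k$ arcs at each vertex, and we choose a bijection between them. This scheme goes back to H\"aggkvist \cite{Haggkvist} for $k=1$, and a version with large $k$ is used in \cite{BHLMT}. Any choice of bijections partitions the arcs into homomorphic images of $T$. The task is to prevent a copy from visiting a vertex twice. In the last rounds there are far fewer unused arcs at a vertex than there are vertices in a copy. Moreover, the order of $D$ is not bounded in terms of $\ell$, so we cannot take a union bound over its vertices.

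There are three ways for the bijection at a vertex to fail. First, one copy may already contain many of the $k$ possible targets. To prevent this, we do not fix the subdigraphs in advance. We obtain them by repeated bisection, and we postpone each bisection until it is needed. At that moment we make sure that the current vertex set of every copy is split evenly in every neighbourhood (Lemma~\ref{lem:split}). The vertices that a copy gains between two consecutive bisections are few compared with the degree of the digraph that is waiting to be split.

Second, many of the $k$ copies may contain the same target $w$. The proportion of copies that contain $w$ is a function on the vertices of $D$, and a random choice of bijections roughly replaces this function by its average over neighbours (Lemma~\ref{lem:move}). Our subdigraphs have no small dense subgraphs, so a logarithmic number of such averagings makes the function uniformly small (Lemma~\ref{lem:mix}).

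Third, a vertex of $T$ may have to wait for a long time between two of its children, and during this time no averaging takes place. We show that only a few targets can become problematic while it waits, and for each potential target we reserve a few copies that promise not to visit it. We explore $T$ depth first and leave the largest branch to the end, as in the heavy path decomposition \cite{ST}. Consequently only $O(\log\ell)$ vertices wait at any time, and the reservations remain cheap.

\subsection{Key lemmas}

Throughout the paper $\log$ has base $2$, $L$ is an integer that is at least a sufficiently large absolute constant $L_0$, and
\[
\delta=L^{-2}.
\]
We use the assumption $L\ge L_0$ in numerical estimates without comment.

Let $F$ be an $m$-regular digraph on a vertex set $V$, where $m\ge1$. A \emph{$k$-factor} of $F$ is a $k$-regular spanning subdigraph. A \emph{neighbour} of a vertex is an in-neighbour or an out-neighbour. For sets $X,Y\subset V$, which may intersect, $e_F(X,Y)$ is the number of arcs of $F$ from $X$ to $Y$. For a function $g\colon V\to[0,\infty)$ we define
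\[
(A_Fg)(u)=\frac1m\sum_{x\in N_F^-(u)}g(x)
\qquad\text{and}\qquad
\load{g}{F}=\max_{v\in V}\;\max_{*\in\{+,-\}}\;\frac1m\sum_{x\in N_F^*(v)}g(x).
\]
We call $\load{g}{F}$ the \emph{load} of $g$ on $F$. The load is subadditive in $g$, it is at most $\frac1m\sum_xg(x)$, and it does not change when all arcs of $F$ are reversed. The load of a set is the load of its indicator function.

A family of functions $V\to[0,1]$ is \emph{locally small} in $F$ if, for every vertex $v$, at most $2^{10L}$ of its members are non-zero on some neighbour of $v$. The first lemma splits a digraph into two exactly regular parts that behave like random ones. Its error terms do not depend on $|V|$.

\begin{lem}\label{lem:split}
Let $F$ be an $m$-regular digraph with $m\le2^{2L}$, let $\cG$ be a family of functions that is locally small in $F$, and let $m=m_1+m_2$ with $m_1,m_2$ positive integers. Then $F$ is the arc-disjoint union of an $m_1$-factor $F_1$ and an $m_2$-factor $F_2$ such that, for $j\in\{1,2\}$,
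\begin{enumerate}
\item\label{split:load} $\load{g}{F_j}\le(1+1/L)\load{g}{F}+L^8/m_j$ for every $g\in\cG$;
\item\label{split:sets} $e_{F_j}(X,Y)/m_j\le(1+1/L)\,e_F(X,Y)/m+L^8(|X|+|Y|)/m_j$ whenever $|X|+|Y|\le2^{2L}$.
\end{enumerate}
\end{lem}

We say that $F$ is \emph{$\ell$-sparse} if $e_F(X,Y)\le L^{16}(|X|+|Y|)$ whenever $|X|+|Y|\le80\ell L^{15}$. This property is also preserved when all arcs are reversed. The second lemma says that averaging over such digraphs flattens any function of small total mass.

\begin{lem}\label{lem:mix}
Let $\ell\le2^L$ and $k\ge L^{20}$, and let $G_1,\dots,G_{2L}$ be $\ell$-sparse $k$-regular digraphs on $V$. If $f\colon V\to[0,1]$ satisfies $\sum_xf(x)\le5\ell L^{13}$, then $A_{G_{2L}}\cdots A_{G_1}f\le\delta/4$ at every vertex.
\end{lem}

The third lemma performs one round of the embedding. In its statement, $Z(C)$ is the set of vertices that a token $C$ must avoid, and $Z'(C)$ is a set that we wish to keep track of.

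\begin{lem}\label{lem:move}
Let $G$ be a $k$-regular digraph on $V$, where $L^{20}\le k\le2^L$. Suppose that there are $k$ tokens at each vertex, and that each token $C$ has sets $Z(C),Z'(C)\subset V$ with $|Z'(C)|\le2^{3L}$. Call an arc $vw$ \emph{heavy} if more than $2\delta k$ tokens $C$ at $v$ have $w\in Z(C)$. Assume that
\begin{enumerate}
\item\label{move:row} for each token $C$ at a vertex $v$, the set $Z(C)$ contains at most $\delta k$ out-neighbours of $v$;
\item\label{move:heavy} each vertex is the tail of at most $L^{12}$ heavy arcs and the head of at most $L^{12}$ heavy arcs;
\item\label{move:free} for each arc $vw$, at least $L^{12}$ tokens $C$ at $v$ have $w\notin Z(C)$.
\end{enumerate}
Let $h^w(x)$ be the proportion of tokens $C$ at $x$ with $w\in Z'(C)$. Then every token $C$ can be moved along one arc to a vertex outside $Z(C)$, with each arc used by exactly one token, so that the following holds. For all $u,w\in V$, the proportion of tokens $C$ arriving at $u$ that have $w\in Z'(C)$ is at most
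\[
(1+7\delta)(A_Gh^w)(u)+2L^{12}/k.
\]
\end{lem}

We use two standard probabilistic tools (see \cite{AS}). If $X$ is a sum of independent random variables with values in $[0,b]$ and $\mathbb{E}X\le\mu$, then
\begin{equation}\label{eq:chernoff}
\mathbb{P}\big[X>(1+\eps)\mu+t\big]\le\exp\big(-\eps t/(2b)\big)\qquad\text{for }0<\eps\le1\text{ and }t\ge0.
\end{equation}
This form of Chernoff's bound follows by applying Markov's inequality to $(1+\eps)^{X/b}$. The Lov\'asz Local Lemma concerns finitely many events $E_i$ with a dependency graph $\sim$. It states that with positive probability none of them occurs, provided that there are numbers $x_i\in(0,1)$ with $\mathbb{P}[E_i]\le x_i\prod_{j\sim i}(1-x_j)$ for all $i$. In particular this holds if each event has probability at most $p$ and at most $\Delta$ neighbours, where $ep(\Delta+1)\le1$.

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
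Put $L=\lceil\log\ell\rceil+L_0$. It suffices to prove the conclusion for all $k\ge L^{20}$. Such a $k$ is a sum of integers from $[L^{20},2L^{20})$, and by K\H{o}nig's theorem $D$ is an arc-disjoint union of $1$-factors. We may therefore assume that $L^{20}\le k<2L^{20}\le2^L$. Write $V=V(D)$ and $r=k\ell\le2^{2L}$.

\step{1}{Describing the process}

Root $T$ at any vertex $t_0$, and let $T_a$ denote the subtree consisting of $a$ and its descendants. List the vertices as $t_0,t_1,\dots,t_\ell$ in the order in which they are first reached by a depth-first search that explores the children of each vertex in non-decreasing order of the sizes of their subtrees. A proper ancestor $c$ of $b$ is \emph{open for $b$} if $b$ does not lie in the subtree of the last child of $c$. In that case the child of $c$ whose subtree contains $b$ has a subtree of order at most $|T_c|/2$. Hence at most $L$ vertices are open for $b$.

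Let $\cC$ be an index set of size $k|V|$, whose elements we call \emph{copies}. For each $C\in\cC$ we construct a map $\varphi_C\colon V(T)\to V$. We begin by defining $\varphi_C(t_0)$ so that each vertex is used $k$ times. In round $i$, for $i=1,\dots,\ell$, we choose a $k$-factor $F_i$ of $D$ that is arc-disjoint from the earlier ones, and we embed $b=t_i$. Let $a$ be the parent of $b$. Set $G_b=F_i$ if the edge of $T$ between $a$ and $b$ is directed towards $b$, and otherwise let $G_b$ be the reverse of $F_i$. We shall define $\varphi_C(b)$ so that $C\mapsto(\varphi_C(a),\varphi_C(b))$ is a bijection from $\cC$ to the arcs of $G_b$. It follows that each set
\[
\cC(b,v)=\{C\in\cC:\varphi_C(b)=v\}
\]
has exactly $k$ elements.

As soon as a vertex $a$ has been embedded, we choose for each copy $C$ a \emph{reserved set} $R_a(C)$ of neighbours of $\varphi_C(a)$ in $D$. Define
\begin{align*}
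O_a(C)&=\{\varphi_C(t):t\text{ precedes }a\}\;\cup\bigcup_{c\text{ open for }a}R_c(C),\\
Y_{a,i}(C)&=\{\varphi_C(t_j):j<i\text{ and }t_j\in T_a\}.
\end{align*}
If $b=t_i$ has parent $a$, then the vertices preceding $b$ are those preceding $a$ together with some vertices of $T_a$. The vertices open for $b$ are those open for $a$, together with $a$ itself unless $b$ is its last child. Therefore
\begin{equation}\label{eq:nested}
O_a(C)\subset O_b(C)\subset O_a(C)\cup Y_{a,i}(C)\cup R_a(C).
\end{equation}
For $w,x\in V$, let $f_a^w(x)$ be the proportion of copies $C\in\cC(a,x)$ with $w\in O_a(C)$, and let $g_{a,i}^w(x)$ be the proportion with $w\in Y_{a,i}(C)$. We put $g_{a,i}^w=0$ if $a$ has not been embedded before round $i$.

The factors are obtained by bisection. Form a binary tree of intervals with root $[\ell]=\{1,\dots,\ell\}$, in which each interval $I$ with $|I|\ge2$ has two children: its first $\lceil|I|/2\rceil$ elements and its last $\lfloor|I|/2\rfloor$ elements. This tree has depth less than $L$ and fewer than $2\ell$ nodes. Each interval $I$ will receive a $k|I|$-factor $D_I$, starting with $D_{[\ell]}=D$. At the beginning of round $i$ we go through the intervals $I$ with $\min I=i$ and $|I|\ge2$, from largest to smallest, and split $D_I$ into the factors of the two children of $I$. We then put $F_i=D_{\{i\}}$. For each of these splits we use Lemma~\ref{lem:split} with the family $\cG_i$ consisting of
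\begin{itemize}
\item the indicator function of $Y_{t_0,i}(C)$, the set of vertices used so far by $C$, for every copy $C$;
\item the function $g_{a,i}^w$, for every $a\in V(T)$ and $w\in V$;
\item the indicator function of every reserved set chosen so far.
\end{itemize}
For a given vertex $v$, the numbers of functions of these three kinds that are non-zero on a neighbour of $v$ in $D$ are at most $2rk(\ell+1)$, $2rk(\ell+1)^2$ and $(2r)^2k(\ell+1)$, respectively. So $\cG_i$ is locally small in $D$, and hence in every factor of $D$.

We maintain the following properties for every embedded vertex $b$, every copy $C$ and all $w\in V$.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P:avoid} If $b=t_i$ has parent $a$, then $\varphi_C(b)\notin O_a(C)\cup Y_{a,i}(C)$.
\item\label{P:rec} If $b$ has parent $a$, then $f_b^w\le(1+7\delta)A_{G_b}f_a^w+L^{13}/k$.
\item\label{P:small} $f_b^w\le\delta$.
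\item\label{P:reserve} If $w$ is a neighbour of $v$ in $D$, then exactly $2L^{12}$ copies $C\in\cC(b,v)$ have $w\in R_b(C)$, and none of them has $w\in O_b(C)$.
\item\label{P:load} $\load{R_b(C)}{D_I}\le9L^{12}/k$ for every interval $I$ whose factor had been defined when $R_b(C)$ was chosen.
\end{enumerate}
The set in \ref{P:avoid} contains the images of all vertices that precede $b$, so \ref{P:avoid} makes each $\varphi_C$ injective. Every arc of $D$ lies in exactly one $F_i$ and is used by exactly one copy. Thus the theorem follows if the process can be completed.

For the root we have $O_{t_0}(C)=\emptyset$, so \ref{P:small} holds, and its reserved sets are chosen as in Step~5 below. Now assume that rounds $1,\dots,i-1$ have been completed, and let $b=t_i$ have parent $a$.

\step{2}{Properties of the next factor}

\begin{claim}\label{claim:factor}
The factor $F_i$ has the following properties.
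\begin{enumerate}
\item\label{F:sparse} It is $\ell$-sparse.
\item\label{F:reserve} Every reserved set chosen so far has load at most $L^{13}/k$ on $F_i$.
\item\label{F:grow} Every set $Y_{t_0,i}(C)$ and every function $g_{a,i}^w$ has load at most $L^{10}/k$ on $F_i$.
\end{enumerate}
\end{claim}

\begin{proof}
The factor $F_i$ arises from $D$ by fewer than $L$ splits, all factors involved have degree at least $k$, and $(1+1/L)^L<3$. Let $s=|X|+|Y|\le80\ell L^{15}\le2^{2L}$. Since $e_D(X,Y)\le s^2$, repeated use of Lemma~\ref{lem:split}\ref{split:sets} gives
\[
e_{F_i}(X,Y)\le3k\left(\frac{s^2}{r}+\frac{L^9s}{k}\right)=\left(\frac{3s}{\ell}+3L^9\right)s\le L^{16}s.
\]
This proves \ref{F:sparse}.

For \ref{F:reserve}, take the smallest interval containing $i$ whose factor had been defined when the reserved set was chosen. The set belongs to the family used in every later split. By \ref{P:load} and Lemma~\ref{lem:split}\ref{split:load}, its load on $F_i$ is at most $3(9L^{12}+L^9)/k\le L^{13}/k$.

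For \ref{F:grow}, let $h_j$ be either the indicator function of $Y_{t_0,j}(C)$ or the function $g_{a,j}^w$, for $1\le j\le i$. In both cases $h_j\in\cG_j$ and $h_1\le h_2\le\dots\le h_i$. Also, $\sum_xh_1(x)\le1$, and $\sum_xh_j(x)$ increases by at most $1$ in each round. In the second case this is because $\sum_xg_{a,j}^w(x)$ is $1/k$ times the number of copies with $w\in Y_{a,j}(C)$, and in each round exactly $k$ copies are extended to $w$.

Let $[\ell]=I_0\supset I_1\supset\dots\supset I_p=\{i\}$ be the intervals containing $i$. Put $j_q=\min I_q$, and let $\beta_q$ be the load of $h_{j_q}$ on $D_{I_q}$. Then $\beta_0\le1/k$. The interval $I_{q-1}$ is split in round $j_{q-1}$, so the load of $h_{j_{q-1}}$ on $D_{I_q}$ is at most $(1+1/L)\beta_{q-1}+L^8/k$. Furthermore, $j_q-j_{q-1}\le|I_q|+1\le2|I_q|$. Hence the non-negative function $h_{j_q}-h_{j_{q-1}}$ has sum at most $2|I_q|$, and so its load on the $k|I_q|$-regular digraph $D_{I_q}$ is at most $2/k$. Therefore
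\[
\beta_q\le(1+1/L)\beta_{q-1}+(L^8+2)/k,
\]
which gives $\beta_p\le3L(L^8+2)/k\le L^{10}/k$.
\end{proof}

\step{3}{Embedding the next vertex}

We apply Lemma~\ref{lem:move} to $G_b$. The tokens at $v$ are the copies in $\cC(a,v)$, and
\[
Z(C)=O_a(C)\cup Y_{a,i}(C),\qquad Z'(C)=O_b(C).
\]
Both sets are already determined, and $|Z'(C)|\le\ell+2rL\le2^{3L}$.

\begin{claim}\label{claim:hyp}
Conditions \ref{move:row}, \ref{move:heavy} and \ref{move:free} of Lemma~\ref{lem:move} hold.
\end{claim}

\begin{proof}
The set $Z(C)$ is contained in the union of $Y_{t_0,i}(C)$ and at most $L$ reserved sets. By Claim~\ref{claim:factor}, it contains at most $L^{10}+L^{14}\le\delta k$ out-neighbours in $G_b$ of any vertex. This is \ref{move:row}.

If an arc $vw$ is heavy, then $g_{a,i}^w(v)>\delta$, because $f_a^w(v)\le\delta$ by \ref{P:small}. Claim~\ref{claim:factor}\ref{F:grow} gives, for every $v$ and every $w$ respectively,
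\begin{align*}
\sum_{w\in N^+_{G_b}(v)}g_{a,i}^w(v)&\le\frac1k\sum_{C\in\cC(a,v)}\big|Y_{t_0,i}(C)\cap N^+_{G_b}(v)\big|\le L^{10},\\
\sum_{v\in N^-_{G_b}(w)}g_{a,i}^w(v)&\le k\load{g_{a,i}^w}{F_i}\le L^{10}.
\end{align*}
As $L^{10}/\delta=L^{12}$, this proves \ref{move:heavy}.

Finally, fix an arc $vw$ of $G_b$, and consider the $2L^{12}$ copies $C\in\cC(a,v)$ with $w\in R_a(C)$. By \ref{P:reserve}, none of them has $w\in O_a(C)$. Suppose that one of them has $w=\varphi_C(t)$ for some $t\in T_a$ that precedes $b$. Since $w\ne v$, we have $t\ne a$, so $t\in T_{b'}$ for a child $b'$ of $a$ that precedes $b$. If $t\ne b'$, then the parent $t'$ of $t$ lies in $T_{b'}$, and so $a$ is open for $t'$. This gives $w\in R_a(C)\subset O_{t'}(C)$, contrary to \ref{P:avoid} for $t$. Hence $t=b'$, which means that $C$ has used an arc of $D$ between $v$ and $w$. There are at most two such arcs, and each is used at most once. Thus at least $2L^{12}-2\ge L^{12}$ of these copies have $w\notin Z(C)$, proving \ref{move:free}.
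\end{proof}

Let $\varphi_C(b)$ be the vertex to which Lemma~\ref{lem:move} moves $C$. Then \ref{P:avoid} holds for $b$. By \eqref{eq:nested} and \ref{P:reserve}, the function $h^w$ in that lemma satisfies $h^w\le f_a^w+g_{a,i}^w+2L^{12}/k$. Also, $A_{G_b}g_{a,i}^w\le L^{10}/k$ by Claim~\ref{claim:factor}\ref{F:grow}. Hence
\[
f_b^w\le(1+7\delta)\left(A_{G_b}f_a^w+\frac{L^{10}+2L^{12}}{k}\right)+\frac{2L^{12}}{k}\le(1+7\delta)A_{G_b}f_a^w+\frac{L^{13}}{k},
\]
which is \ref{P:rec}.

\step{4}{Bounding the proportion of copies that must avoid a given vertex}

We now prove \ref{P:small} for $b$ by iterating \ref{P:rec}. Note that $(1+7\delta)^{2L}\le2$ and that the averaging operators preserve constants. If $b$ has depth less than $2L$, then we iterate up to the root, where $f_{t_0}^w=0$, and obtain $f_b^w\le4L^{14}/k\le\delta$.

Otherwise, let $c=b_0,b_1,\dots,b_{2L}=b$ be the path to $b$ from its ancestor at distance $2L$. Then
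\[
f_b^w\le2A_{G_{b_{2L}}}\cdots A_{G_{b_1}}f_c^w+4L^{14}/k.
\]
At most $k\ell$ copies use $w$ for a vertex that precedes $c$. For each of the at most $L$ vertices $c'$ that are open for $c$, property \ref{P:reserve} shows that at most $2r\cdot2L^{12}$ copies have $w\in R_{c'}(C)$. Consequently,
\[
\sum_xf_c^w(x)=\frac1k\big|\{C\in\cC:w\in O_c(C)\}\big|\le\ell+4\ell L^{13}\le5\ell L^{13}.
\]
The digraphs $G_{b_q}$ are $\ell$-sparse by Claim~\ref{claim:factor}\ref{F:sparse}, applied in the rounds in which they were chosen. Lemma~\ref{lem:mix} therefore gives $f_b^w\le\delta/2+4L^{14}/k\le\delta$.

\step{5}{Choosing the reserved sets}

We treat each vertex $v\in V$ separately. For every neighbour $w$ of $v$ in $D$, property \ref{P:small} shows that at least $k/2$ copies $C\in\cC(b,v)$ have $w\notin O_b(C)$. Choose $2L^{12}$ of them uniformly at random, independently for different $w$, and put $w$ into their reserved sets. This ensures \ref{P:reserve}.

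Fix $C\in\cC(b,v)$, an interval $I$ whose factor has been defined, and an in-neighbourhood or out-neighbourhood $N$ of a vertex $u$ in $D_I$. The size of $R_b(C)\cap N$ is a sum of independent indicator variables, and its mean is at most $(4L^{12}/k)\cdot k|I|=4L^{12}|I|$. By \eqref{eq:chernoff} with $\eps=1$ and $t=L^2$, it exceeds $9L^{12}|I|$ with probability at most $e^{-L^2/2}$. The intersection is empty unless $u$ and $v$ have a common neighbour, so there are at most $k\cdot2\ell\cdot2(2r)^2\le2^{8L}$ choices of $C$, $I$ and $N$ to consider. By a union bound, the sets $R_b(C)$ with $C\in\cC(b,v)$ can be chosen to satisfy \ref{P:load}.

This completes round $i$, and with it the proof.
\end{proof}

\subsection{Proofs of the undirected results}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Orient each component of the graph along an Euler tour. The result is a $k\ell$-regular digraph. Apply Theorem~\ref{thm:main} to it with any orientation of $T$, and then forget the orientations.
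\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
Let $A$ and $B$ be the vertex classes of the graph. Replace each edge by two opposite arcs, obtaining a $k\ell$-regular digraph. Orient all edges of $T$ from one of its two colour classes to the other, and apply Theorem~\ref{thm:main}. Since $T$ is connected, each copy has all its arcs directed from $A$ to $B$, or all its arcs directed from $B$ to $A$. The copies of the first kind form the required decomposition.
\end{proof}

\subsection{Structure of the paper}

It remains to prove the three key lemmas. Lemma~\ref{lem:split} takes the most work and occupies Section~\ref{sec:split}. Sections~\ref{sec:mix} and~\ref{sec:move} contain the proofs of Lemmas~\ref{lem:mix} and~\ref{lem:move}, and Section~\ref{sec:conclusion} discusses what remains open.

\section{Splitting a regular digraph}\label{sec:split}

In this section we prove Lemma~\ref{lem:split}. We first split a bipartite graph into two equal halves, and then deduce the statement for unequal parts.

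\subsection{The setup}

Put $M=2^{10L}$ and $\eps=L^{-3}$. Let $H$ be a bipartite graph. Suppose that for each vertex $v$ we are given a family $W_v$ of at most $M$ \emph{weightings}, each of which assigns a number $p_e\in[0,1]$ to every edge $e$ at $v$. For $p\in W_v$ and a subgraph $H'$, let $p(H')$ be the sum of $p_e$ over the edges of $H'$ at $v$. A \emph{halving} of $H$ is a partition of its edges into spanning subgraphs $H_1$ and $H_2$ such that every vertex has the same degree in both. We write $e_H(S)$ for the number of edges of $H$ inside a vertex set $S$.

\begin{lem}\label{lem:halve}
If all degrees of $H$ are even and at most $2^{2L}$, then $H$ has a halving $H_1,H_2$ such that, for $j\in\{1,2\}$,
\begin{enumerate}
\item $p(H_j)\le(1+\eps)p(H)/2+L^6$ for every vertex $v$ and every $p\in W_v$;
\item $e_{H_j}(S)\le(1+\eps)e_H(S)/2+L^6|S|$ for every set $S$ of at most $2^{2L}$ vertices.
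\end{enumerate}
\end{lem}

We shall remove short cycles from $H$ and halve each of them at random. This way of preserving degrees is due to Chu, Gao, Peng, Sachdeva, Sawlani and Wang \cite{Chu}, and we apply the Local Lemma to connected sets as Bilu and Linial \cite{BL} do. What is left has large girth, so small sets are automatically sparse in it and only the weightings need attention.

\subsection{Balancing the weightings}

The next lemma uses the floating variable method of Beck and Fiala \cite{BF}, with an exponential potential of the kind used in \cite{LRR,BLV}. There is a separate potential for each vertex, which is why the order of the graph does not appear in the bound.

\begin{lem}\label{lem:round}
If all degrees of $H$ are even, then $H$ has a halving $H_1,H_2$ such that $p(H_j)\le(1+\eps)p(H)/2+L^5$ for $j\in\{1,2\}$, every vertex $v$ and every $p\in W_v$.
\end{lem}

\begin{proof}
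Call a vector $x\in\mathbb{R}^{E(H)}$ \emph{balanced} if $\sum_{e\ni v}x_e=0$ for every vertex $v$. Halvings correspond to balanced vectors with entries in $\{-1,1\}$. For a balanced $x\in[-1,1]^{E(H)}$, call an edge $e$ \emph{floating} if $|x_e|<1$, and let $d_v$ be the number of floating edges at $v$. Since the degree of $v$ is even, $d_v\ne1$. Call $v$ \emph{active} if $d_v>8$. Put $\lambda=\eps/18$ and
\[
\Phi_v(x)=\sum_{p\in W_v}\;\sum_{\sigma\in\{-1,1\}}\exp\Big(\sigma\lambda\sum_{e\ni v}p_ex_e-9\lambda^2\sum_{e\ni v}p_e^2x_e^2\Big).
\]

\begin{claim}\label{claim:float}
Let $x\in[-1,1]^{E(H)}$ be balanced, with at least one floating edge and with $\Phi_v(x)\le2M$ for every active $v$. Then there is a balanced $x'\in[-1,1]^{E(H)}$ that agrees with $x$ on the non-floating edges, has fewer floating edges, and satisfies $\Phi_v(x')\le2M$ for every $v$ that is active for $x$.
\end{claim}

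\begin{proof}
If there is no active vertex, take a cycle of floating edges, which exists because $d_v\ne1$ for all $v$. The cycle is even. Alternately add and subtract $\tau$ along it, and increase $\tau$ until some entry reaches $\pm1$.

Now suppose that there is an active vertex. Consider the balanced vectors $x'\in[-1,1]^{E(H)}$ that agree with $x$ on the non-floating edges and satisfy $\Phi_v(x')\le2M$ for all $v$ that are active for $x$. They form a non-empty compact set, and we choose $x'$ in this set to maximise $\sum_e(x'_e)^2$. Suppose that $x'$ has the same floating edges as $x$. We look for a non-zero balanced vector $y$, supported on the floating edges, such that $\Phi_v(x'+\tau y)\le\Phi_v(x')$ for every active $v$ and all sufficiently small $|\tau|$. One of the two signs of $\tau$ then increases the sum of squares, giving a contradiction.

Fix an active vertex $v$. For $q=(p,\sigma)$, let $\omega_q>0$ be the corresponding term of $\Phi_v(x')$, and put $a_{q,e}=\sigma\lambda p_e-18\lambda^2p_e^2x'_e$ for each edge $e$ at $v$. As $18\lambda\le1$, we have $|a_{q,e}|\le2\lambda p_e$. Write $\langle a_q,y\rangle=\sum_{e\ni v}a_{q,e}y_e$, and define
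\[
Q(y)=\sum_q\omega_q\langle a_q,y\rangle^2,\qquad B_e=\sum_q\omega_qp_e^2,\qquad B(y)=\sum_{e\ni v}B_ey_e^2.
\]
Taylor expansion gives
\[
\Phi_v(x'+\tau y)=\Phi_v(x')+\tau\sum_q\omega_q\langle a_q,y\rangle+\tau^2\big(Q(y)/2-9\lambda^2B(y)\big)+O(\tau^3).
\]
Edges with $B_e=0$ do not affect $\Phi_v$. For the other floating edges at $v$, use the coordinates $z_e=\sqrt{B_e}\,y_e$. In these coordinates $B$ is the square of the Euclidean norm, and $Q$ is a positive semidefinite form whose diagonal entries are at most $4\lambda^2$. So at most $d_v/4$ of its eigenvalues exceed $16\lambda^2$.

We require $z$ to be orthogonal to the corresponding eigenvectors, and we require the coefficient of $\tau$ to vanish. These are at most $1+d_v/4$ homogeneous linear conditions on $y$. They imply that $Q(y)\le16\lambda^2B(y)$, so the coefficient of $\tau^2$ is at most $-\lambda^2B(y)$. If $B(y)>0$, then $\Phi_v$ does not increase for small $|\tau|$. If $B(y)=0$, then $\Phi_v$ is constant along the line.

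There are $\sum_vd_v/2$ variables. Being balanced imposes one condition for each vertex with $d_v>0$. An inactive vertex with $d_v>0$ thus accounts for $1\le d_v/2$ conditions, and an active vertex for at most $2+d_v/4<d_v/2$. Since there is an active vertex, there are more variables than conditions, and the required $y$ exists.
\end{proof}

Start from $x=0$, where $\Phi_v\le2M$ for all $v$, and apply Claim~\ref{claim:float} until no edge is floating. Fix $v$ and $p\in W_v$, and consider the first vector $x$ in this sequence for which $v$ is inactive. It satisfies $\Phi_v(x)\le2M$, and so
\[
\Big|\sum_{e\ni v}p_ex_e\Big|\le9\lambda\,p(H)+\frac{\ln(2M)}{\lambda}.
\]
After this point at most eight entries at $v$ change, each by at most $2$. The final halving therefore satisfies
\[
|p(H_1)-p(H_2)|\le\eps p(H)/2+18L^3\ln(2M)+16\le\eps p(H)+L^5,
\]
which proves the lemma.
\end{proof}

\subsection{Halving the short cycles}

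\begin{proof}[Proof of Lemma~\ref{lem:halve}]
Take a maximal family of edge-disjoint cycles of length at most $5L$, and call its members \emph{short}. Let $J$ be their union, and let $K$ consist of the remaining edges. All degrees of $K$ are even, so Lemma~\ref{lem:round} gives a halving $K_1,K_2$ of $K$.

Every set $S$ with $|S|\le2^{2L}$ satisfies $e_K(S)\le2|S|$. Otherwise $K[S]$ would have a subgraph of minimum degree at least $3$. As its girth exceeds $5L$, a ball of radius $2L$ in that subgraph would contain more than $2^{2L}$ vertices.

Each short cycle is the union of two alternating matchings. Put one of them into $J_1$ and the other into $J_2$, deciding by an independent fair coin for each cycle. This gives a halving of $J$. For each non-empty set $S$ that is connected in $H$, define an event $E_S$ as follows. If $S=\{v\}$, it is the event that $p(J_j)>(1+\eps)p(J)/2+L^6/2$ for some $p\in W_v$ and some $j$. If $|S|\ge2$, it is the event that $e_{J_j}(S)>(1+\eps)e_J(S)/2+L^6|S|/2$ for some $j$. A short cycle contributes at most $5L$ to each of these quantities, so \eqref{eq:chernoff} gives
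\[
\mathbb{P}[E_S]\le2M\exp\big(-L^2|S|/20\big)\le M^{-7|S|}.
\]

The event $E_S$ is determined by the coins of the short cycles that meet $S$. Write $S'\sim S$ if some short cycle meets both sets. A vertex shares a short cycle with at most $5L\cdot2^{2L}\le M$ vertices. Since $H$ has maximum degree at most $M$, a vertex lies in at most $(eM)^i$ connected sets of size $i$. With $x_S=M^{-6|S|}$ we obtain
\[
\sum_{S'\sim S}x_{S'}\le|S|M\sum_{i\ge1}(eM^{-5})^i\le|S|/2.
\]
Hence $x_S\prod_{S'\sim S}(1-x_{S'})\ge M^{-6|S|}e^{-|S|}\ge\mathbb{P}[E_S]$. By the Local Lemma, we can choose the coins so that no event $E_S$ occurs.

Summing over the components of $H[S]$ shows that $e_{J_j}(S)\le(1+\eps)e_J(S)/2+L^6|S|/2$ for every set $S$, connected or not. The halving given by $H_j=J_j\cup K_j$ now has both required properties.
\end{proof}

\subsection{Splitting into unequal parts}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
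Let $H$ be the $m$-regular bipartite graph that has two vertices $v^+,v^-$ for each vertex $v$ of $F$, and an edge $u^+v^-$ for each arc $uv$. Regular spanning subgraphs of $H$ correspond to factors of $F$. Each $g\in\cG$ defines a weighting at each vertex $v^{\pm}$, which gives the edge to $u^{\mp}$ the weight $g(u)$. We keep only the non-zero weightings. Since $\cG$ is locally small, at most $M$ remain at each vertex.

We treat the two conclusions together. A \emph{test} is a pair $(\psi,b)$ in which either $\psi(H')=p(H')$ for one of these weightings $p$ and $b=1$, or $\psi(H')=e_{H'}(S)$ and $b=|S|\le2^{2L}$. In both cases $\psi$ is additive over edge-disjoint subgraphs, it is at most $b$ on a matching, and $\psi(H)\le bm$. It suffices to split $H$ into an $m_1$-regular and an $m_2$-regular spanning subgraph such that, for every test, the value of $\psi$ on the part of degree $m_j$ is at most
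\begin{equation}\label{eq:test}
(1+1/L)\,m_j\,\psi(H)/m+L^8b.
\end{equation}
Indeed, the weightings then give \ref{split:load}, and the sets $S=\{x^+:x\in X\}\cup\{y^-:y\in Y\}$ give \ref{split:sets}.

Put $H^0=H$. Suppose that $H^i$ is regular of degree $n_i=\lfloor m/2^i\rfloor\ge1$. If $n_i$ is odd, remove a perfect matching from it. Then use Lemma~\ref{lem:halve} to halve what remains into $H^{i+1}$ and $\widetilde H^{i+1}$. After at most $2L+1$ such operations the degree is zero. The removed matchings and the graphs $\widetilde H^i$ partition the edges of $H$ into at most $4L+2$ regular \emph{pieces}.

By induction on $i$, the values of $\psi$ on $H^i$ and on $\widetilde H^i$ are at most
\[
\Big(\frac{1+\eps}{2}\Big)^i\psi(H)+3L^6b\le\Big(1+\frac1L\Big)(n_i+1)\frac{\psi(H)}{m}+3L^6b\le\Big(1+\frac1L\Big)n_i\frac{\psi(H)}{m}+4L^6b.
\]
Here we used $(1+\eps)^{2L+1}\le1+1/L$ and $m/2^i\le n_i+1$. Since $\psi$ is at most $b$ on each removed matching, every union of pieces of total degree $m_j$ satisfies the bound \eqref{eq:test}.

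It remains to find a union of pieces of degree $m_1$; the other pieces then have total degree $m_2$. We show by downward induction on $i$ that every integer $n\in[0,n_i]$ is the degree of a union of pieces contained in $H^i$. This is clear when $n_i=0$, and it follows from the induction hypothesis when $n\le n_{i+1}$. Otherwise take the pieces in $H^i\setminus H^{i+1}$. Their total degree is $n_i-n_{i+1}\le n_{i+1}+1\le n$, and the missing degree lies in $[0,n_{i+1}]$, so the induction hypothesis applies again.
\end{proof}

\section{Averaging over sparse factors}\label{sec:mix}

We follow the set of vertices at which the function is large, and show that it shrinks by half with each averaging.

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Put $f_0=f$ and $f_q=A_{G_q}f_{q-1}$. All these functions take values in $[0,1]$. For $0\le q\le2L$, define
\[
\theta_q=\frac{\delta}{8}+\frac{q\delta}{16L},\qquad X_q=\{x\in V:f_q(x)>\theta_q\}.
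\]
Then $|X_0|\le40\ell L^{15}$. For $q\ge1$ and any vertex $y$, we have $f_q(y)\le\theta_{q-1}+|N^-_{G_q}(y)\cap X_{q-1}|/k$. Hence every $y\in X_q$ has more than $k\delta/(16L)\ge L^{17}/16$ in-neighbours in $X_{q-1}$.

We claim that $|X_q|\le|X_{q-1}|/2$ for all $q$. Consider the first $q$ for which this fails, and write $X=X_{q-1}$. Then $X$ is non-empty and $|X|\le|X_0|$. Choose $Y\subset X_q$ of size $\lfloor|X|/2\rfloor+1\le|X|$. We have $|X|+|Y|\le80\ell L^{15}$ and $|X|+|Y|\le3|Y|$, so
\[
e_{G_q}(X,Y)>L^{17}|Y|/16\ge L^{17}(|X|+|Y|)/48>L^{16}(|X|+|Y|).
\]
This contradicts the assumption that $G_q$ is $\ell$-sparse.

It follows that $|X_{2L}|\le2^{-2L}\cdot40\ell L^{15}<1$. Thus $f_{2L}\le\theta_{2L}=\delta/4$ everywhere.
\end{proof}

\section{Moving the tokens}\label{sec:move}

We deal with the heavy arcs greedily and match the remaining arcs to tokens at random.

\begin{proof}[Proof of Lemma~\ref{lem:move}]
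Fix a vertex $v$. Say that a token $C$ at $v$ and an arc $vw$ are \emph{compatible} if $w\notin Z(C)$. By \ref{move:heavy} and \ref{move:free}, we can greedily assign distinct compatible tokens to the heavy arcs leaving $v$. This leaves $k'$ tokens and $k'$ arcs, where $k'\ge k-L^{12}\ge(1-\delta)k$.

Each remaining token is incompatible with at most $\delta k$ arcs, by \ref{move:row}. Each remaining arc is incompatible with at most $2\delta k$ tokens, since it is not heavy. The bipartite graph of compatible pairs therefore has minimum degree at least $k'/2$, and so it has a perfect matching by Hall's theorem. Choose one uniformly at random, independently for different $v$.

We bound the probability that a given token $C$ is matched to a given remaining arc $e$ by a switching argument. Let $\pi$ be a perfect matching with $\pi(C)=e$. There are at least $k'-3\delta k$ tokens $C'$, possibly including $C$, such that $C$ is compatible with $\pi(C')$ and $C'$ is compatible with $e$. Exchanging the arcs of $C$ and $C'$ gives a perfect matching. We can recover $\pi$ and $C'$ from it, because $C'$ is the token now matched to $e$. Hence the probability in question is at most
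\[
\frac{1}{k'-3\delta k}\le\frac{1}{(1-4\delta)k}\le\frac{1+5\delta}{k}.
\]

For $u,w\in V$, let $X_{u,w}$ be the number of tokens $C$ arriving at $u$ with $w\in Z'(C)$. It is a sum of $k$ independent indicator variables, one for each in-neighbour $x$ of $u$. At most $L^{12}$ of the arcs $xu$ are heavy, and for each of the others the indicator has mean at most $(1+5\delta)h^w(x)$. Therefore
\[
\mathbb{E}X_{u,w}\le L^{12}+(1+5\delta)k\,(A_Gh^w)(u).
\]
By \eqref{eq:chernoff} with $\eps=\delta$ and $t=L^4$, with probability at least $1-e^{-L^2/2}$ we have
\begin{equation}\label{eq:arrive}
X_{u,w}\le(1+7\delta)k\,(A_Gh^w)(u)+2L^{12}.
\end{equation}

Let $E_u$ be the event that \eqref{eq:arrive} fails for some $w$. This can only happen for a vertex $w$ that lies in $Z'(C)$ for one of the $k^2$ tokens at in-neighbours of $u$. There are at most $k^22^{3L}\le2^{5L}$ such vertices, so $\mathbb{P}[E_u]\le2^{5L}e^{-L^2/2}$. The event $E_u$ is determined by the matchings at the in-neighbours of $u$, and it is therefore mutually independent of all but at most $k^2\le2^{2L}$ of the other events. By the Local Lemma, there is a choice of matchings for which no $E_u$ occurs. Dividing \eqref{eq:arrive} by $k$ completes the proof.
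\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that a regular graph of suitable degree $d$ can be decomposed into copies of any tree with up to $d/(\log d)^{O(1)}$ edges. We have not tried to optimise the exponent $20$. Our method cannot, however, take $k$ below the order of $\log\ell$, because the proof of Claim~\ref{claim:factor}\ref{F:grow} loses $2/k$ at each of about $\log\ell$ scales. A natural next step towards the conjecture of Graham and H\"aggkvist would be to prove Theorem~\ref{thm:graph} for all $k$ larger than an absolute constant.

For digraphs, some lower bound on $k$ or on $\ell$ is necessary. In the complete digraph on three vertices, every directed path of length two lies in one of the two directed triangles, and so the six arcs cannot be partitioned into such paths. We do not know whether Theorem~\ref{thm:main} holds for all $k\ge2$.

Theorem~\ref{thm:main} also gives information about graphs of odd degree. Replacing each edge by two opposite arcs, we see that every $k\ell$-regular graph with $k\ge C\log^{20}(2\ell)$ contains a family of copies of $T$ that covers each edge exactly twice. When $T$ is a path, each vertex is an end of exactly $2k$ of these copies. The case $k=1$ of this statement for paths is a conjecture of Bondy \cite{Bondy} on perfect path double covers of regular graphs.

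\end{document}
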